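\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\ML}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{^\circ}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{On packing spheres into a tetrahedron\\ (the cannonball pile is optimal)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a regular tetrahedron of edge length $s$ contains at most $(s+1)(s+2)(s+3)/6$ points at mutual distances at least $1$, with equality only for the cannonball pile. This solves the sphere packing problem in a tetrahedral container for every tetrahedral number of spheres, and it confirms a conjecture of Sch\"urmann for this container. We also show that stacks of hexagonal layers are densest packings between two parallel planes that touch them, for any number of layers. The proofs start from the local inequalities in Hales' proof of the Kepler conjecture and need no further computer calculation.
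\end{abstract}

\maketitle

\noindent Mathematics Subject Classification 2020: 52C17; 05B40

\section{Introduction}

Is a pile of cannonballs the best way to fill the tetrahedron around it? Kepler \cite{Kep11} asserted in 1611 that no arrangement puts more spheres into a given container than the close packing does. The limiting form of this claim, in which the walls have receded to infinity, is the theorem of Hales and Ferguson (see \cite{Hal12}, \cite{H17}). For actual containers the claim is often wrong. Sch\"urmann \cite{Sch06} proved that in a smooth convex container an optimal packing of sufficiently many spheres is never a lattice packing or a close packing. In this paper we show that for the regular tetrahedron Kepler's claim holds at infinitely many sizes.

We call $X\subset\R^3$ a \emph{packing set} if its points have mutual distances at least $1$. For a convex body $C$, let $\lambda(C,n)$ be the least $\lambda$ such that $\lambda C$ holds $n$ non-overlapping spheres of diameter $1$. The \emph{container problem} asks for $\lambda(C,n)$ and for the packings attaining it.

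In the plane, Oler \cite{Ole61} solved this problem for an equilateral triangle and all triangular numbers $n$. Wang, Yue and Zeng \cite{WYZ26} recently extended the solution to triangular numbers minus one. In space, exact solutions are known for some small $n$ (see for example \cite{Bez87}). We know of no convex body in $\R^3$ for which the problem had been solved for infinitely many $n$.

Sch\"urmann \cite[Section 4]{Sch06} conjectured that subsets of the face centered cubic (fcc) lattice attain $\lambda(C,n)$ for infinitely many $n$ if $C$ is a polytope whose facets lie in hexagonal planes of that lattice. The basic example is the regular tetrahedron. If its edge length is an integer $k$ and its vertices are fcc points, then it contains $\binom{k+3}{3}$ fcc points. We call this set the \emph{cannonball pile}. Dauenhauer and Zassenhaus \cite{DZ87} proved that the pile is locally optimal. We prove that it is globally optimal.

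\begin{theorem}\label{thm:main}
Let $X$ be a packing set in a regular tetrahedron of edge length $s\ge0$. Then
\[
|X|\le\frac{(s+1)(s+2)(s+3)}{6}.
\]
Equality holds if and only if $s$ is an integer and $X$ is the cannonball pile.
\end{theorem}

Theorem \ref{thm:main} implies the Kepler conjecture, and we use the main inequalities from the proof of that conjecture. By themselves they determine only the leading term $s^3/6$ (see \cite{Sch17} for an explicit error term in spherical containers). Our task is to account exactly for the faces, the edges and the corners.

\section{Packings along flat walls}

The estimate for a single face does not depend on the rest of the container, and it has two further consequences. The first concerns packings between two parallel planes.

\begin{theorem}\label{thm:slab}
Let $w\ge0$. For $R\to\infty$, a packing set in $[0,R]^2\times[0,w]$ has at most
\[
\Bigl(\sqrt2\,w+\frac{2}{\sqrt3}\Bigr)R^2+O(R)
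\]
points.
\end{theorem}

If $w=j\sqrt{2/3}$ with an integer $j\geq 0$, the coefficient equals $(j+1)\cdot2/\sqrt3$. Hence every close packed stack of $j+1$ hexagonal layers is a densest packing in its slab. Moln\'ar \cite{Mol78} determined the densest packings for $w\le1/\sqrt2$, a range which ends before the case $j=1$.

The second consequence is a sharp surface term for the Kepler bound.

\begin{theorem}\label{thm:poly}
Let $P\subset\R^3$ be a three-dimensional convex polytope. For $\lambda\to\infty$, a packing set in $\lambda P$ has at most
\[
\sqrt2\,\vol(\lambda P)+\frac1{\sqrt3}\area(\bd\lambda P)+O(\lambda)
\]
points.
\end{theorem}

Suppose that $P$ has its vertices in the fcc lattice and its facets in hexagonal planes, and that $\lambda$ is an integer. Then the two terms above are the two leading terms of the Ehrhart polynomial of $P$. So in all these polytopes the fcc packing is optimal up to $O(\lambda)$ spheres.

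We give the proofs in Section \ref{sec:proofs}. Section \ref{sec:ext} lists what remains open, and Section \ref{sec:kepler} returns to Kepler's claim.

\section{Proofs}\label{sec:proofs}

Throughout this section we double all lengths. Thus $X$ is a finite set with mutual distances \emph{at least $2$}. Let $B_x$ be the open ball of radius $\sqrt2$ around $x$, and let $U=\bigcup_{x\in X}B_x$.

\medskip

{\bf Idea.}
Hales' inequalities give each point of $X$ a share $4\sqrt2$ of the volume of $U$. We keep two surplus terms, one for the boundary of $U$ and one for points with few neighbors (Proposition \ref{prop:hales}). A point near a wall misses about three neighbors (Proposition \ref{prop:nb}). We then move each wall outward by half the distance between two close packed layers. Beyond the new wall no three of the balls overlap, so the part of $U$ that sticks out can be computed from single balls and pairs. The two surplus terms pay for it (Proposition \ref{prop:wall}). The voids along the edges and at the corners supply the lower order terms (Proposition \ref{prop:edge}).

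\medskip

{\bf I.}
We start with the results that we quote. Put $\vartheta=\arccos\frac13$ and $H=\sqrt{2/3}=\cos\frac\vartheta2$. Define $\kappa$ by
\begin{equation}\label{eq:kappa}
\vartheta\,(2\sqrt2+5\kappa)=\pi\bigl(2\kappa+\tfrac79\sqrt2\bigr),
\end{equation}
and put $a=(\sqrt2+3\kappa)/\pi$, $\sigma=\sqrt2/3-a/2$ and $\nu=\sqrt2\sigma$. In the notation of \cite[Definition 6.70]{Hal12}, $\kappa=8m_2$ and $a=2m_1/\pi$. To six places,
\[
\kappa=0.203316,\quad a=0.644311,\quad\sigma=0.149249,\quad\nu=0.211070.
\]
Let $L(r)=(2.52-r)/0.52$. A \emph{neighbor} of $x\in X$ is a point $y\in X\setminus\{x\}$ with $|y-x|<2.52$. Let $\ML(x)$ be the sum of $L(|y-x|)$ over the neighbors of $x$. The \emph{local annulus inequality} (\cite[Lemma 6.95]{Hal12}, \cite{H17}) states that
\begin{equation}\label{eq:L12}
\ML(x)\le12.
\end{equation}

If $|x-y|=2h<2\sqrt2$, then $\bd B_x$ and $\bd B_y$ meet in a circle of radius $\sqrt{2-h^2}\le1$. We call it the \emph{rim} of $x,y$. Up to a null set, $U$ is tiled by the following \emph{cells}.
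\begin{itemize}
\item A $4$-cell is a Delaunay tetrahedron of $X$ with circumradius less than $\sqrt2$.
\item A $3$-cell is a set $\conv\{x,y,z,q\}$, where $x,y,z\in X$ have circumradius less than $\sqrt2$ and $q\in\bd U$ has distance $\sqrt2$ from all three.
\item A $2$-cell is the union of the triangles $\conv\{x,y,q\}$, where $q$ runs through an arc of the rim of $x,y$ lying in $\bd U$.
\item A $1$-cell is the cone with apex $x\in X$ over $\bd B_x\cap\bd U$.
\end{itemize}
This is the usual decomposition of a union of balls (cf.\ \cite{Ede95}). The cell containing a generic point $p\in U$ is read off from the unique maximizer $q$ of the concave function $\min\{\dist(q,X)^2,2\}-|q-p|^2$.

For saturated packings these are the cells of Marchal (\cite{Mar11}, \cite[Definition 6.51]{Hal12}). There the $1$-cells and $2$-cells are subdivided further, which affects none of the sums below. The \emph{vertices} of a cell $Y$ are its points in $X$, and its \emph{edges} are the pairs of vertices. With $L_+=\max\{L,0\}$, put
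\[
\gamma(Y)=\vol Y-a\sum_{\text{vertices }x}\operatorname{sol}(Y,x)+\frac\kappa\pi\sum_{\text{edges }e}\operatorname{dih}(Y,e)\,L_+(|e|),
\]
where $\operatorname{sol}$ is the solid angle and $\operatorname{dih}$ the dihedral angle. An edge is \emph{critical} if half its length lies in $[h_-,h_+]$, where $h_-=1.2317\ldots$ and $h_+=1.3254$. Let $m(Y)$ be the number of critical edges of $Y$. Hales proves the following for saturated packings \cite[Lemmas 6.69 and 6.92, Theorem 6.93]{Hal12}.
\begin{enumerate}
\item[(H1)] Around a pair at distance less than $2\sqrt2$, the dihedral angles of the cells add up to $2\pi$.
\item[(H2)] If $m(Y)=0$, then $\gamma(Y)\ge0$.
\item[(H3)] For a critical edge $e$ we have $\sum_Y\bigl(\gamma(Y)/m(Y)+\beta(e,Y)\bigr)\ge0$, summed over the cells with edge $e$. The corrections $\beta(e,Y)$ depend only on $e$ and $Y$, and they add up to zero over the critical edges of $Y$.
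\end{enumerate}
These results and \eqref{eq:L12} have been formally verified \cite{H17}.

A $1$-cell has $\gamma$ equal to $\sigma$ times the area of its spherical part. A $2$-cell with edge length $2h\le2.52$ has $\gamma$ equal to its dihedral angle times
\[
g(h)=\tfrac13h(2-h^2)-a(2-\sqrt2h)+\tfrac\kappa\pi L(2h).
\]
We have $g(1)=0.02062\ldots$ and $\frac{g(h)-g(1)}{h-1}=1.3289\ldots-\frac{h^2+h+1}3$. Therefore
\begin{equation}\label{eq:g}
g(h)\ge g(1)\ \text{ on }[1,1.22],\qquad g(h)\ge g(1)+0.16(h-1)\ \text{ on }[1,2/\sqrt3].
\end{equation}
We define a nonnegative measure $S$ by
\[
S(W)=\sigma\area(W\cap\bd U)+\sum_{\{x,y\}:\ |x-y|\le2.44}g\bigl(\tfrac12|x-y|\bigr)\,\theta_{xy}(W).
\]
Here $\theta_{xy}(W)$ is the angular measure of the part of the rim of $x,y$ in $W\cap\bd U$.

\begin{proposition}\label{prop:hales}
$\displaystyle\vol U\ge4\sqrt2\,|X|+\kappa\sum_{x\in X}\bigl(12-\ML(x)\bigr)+S(\R^3)$.
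\end{proposition}

\begin{proof}
We first show that (H1)--(H3) hold for $X$, although $X$ is not saturated. Let $|x-y|=2h<2\sqrt2$, with midpoint $o$. The cells with edge $xy$ depend only on the points of $X$ within distance $1+\sqrt2$ of $o$. Let $B$ be the open ball of radius $\sqrt6>1+\sqrt2$ around $o$. Starting from $X\cap B$, add points on $\bd B$ as long as all distances remain at least $2$.

Suppose that after this a point $z\in B$ could be added. Then $|z-o|^2\ge4-h^2>2$, so every point $v$ already present satisfies
\[
2\langle z-o,z-v\rangle=|z-o|^2+|z-v|^2-|v-o|^2>2+4-6=0.
\]
Thus $z$ could be moved radially to $\bd B$ and added there, a contradiction. So any saturated extension agrees with $X$ in $B$ and has the same cells at $xy$. This proves (H1)--(H3) for all cells that have an edge.

Now sum $\gamma$ over all cells. By (H1) the sum is $\vol U-4\pi a|X|+\kappa\sum_x\ML(x)$, and $4\pi a=4\sqrt2+12\kappa$. The $1$-cells and the $2$-cells with $h\le1.22$ have no critical edge, and they contribute $S(\R^3)$. By (H2) and (H3), the remaining cells contribute a nonnegative amount.
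\end{proof}

\medskip

{\bf II.}
Next we count the neighbors that are missing near a wall. Put
\[
D(t)=\max\{3-12t,\ 2-4t,\ 0\}.
\]
The break points of $D$ are $1/8$ and $1/2$.

\begin{proposition}\label{prop:nb}
Let $x\in X$.
\begin{enumerate}
\item[(i)] If $X$ lies in a half-space and $x$ has distance $t$ from its boundary, then $\ML(x)\le12-D(t)$.
\item[(ii)] If $X$ lies in a wedge of angle $\vartheta$ and $x$ has distances $t_1,t_2$ from the two bounding planes, then $\ML(x)\le12-D(t_1)-D(t_2)$.
\item[(iii)] If $x$ is a vertex of a regular tetrahedron containing $X$, then $\ML(x)\le3$.
\end{enumerate}
\end{proposition}

Reflecting the neighbors that are far from the wall, as we do for (i), is an idea from work on one-sided kissing numbers (see \cite{FT81}, \cite{Mus06}). The count by spherical caps is modeled on \cite[Lemma 6.110]{Hal12}.

\begin{proof}
{\em Preparations.}
Write $L_y=L(|y-x|)$ and $F_m(u,v)=(u^2+v^2-m)/(2uv)$. The function $F_m$ is convex in $u$ if $v^2\ge m$, and increasing in $u$ where $u^2\ge v^2-m$. Two points at distance at least $2$ from each other, and at distances $r,r'$ from a third point, subtend there an angle of at least $\arccos F_4(r,r')$. For $r,r'\in[2,2.78]$ we have
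\begin{equation}\label{eq:angle}
F_4(r,r')\le\cos\bigl(60\dg-9.4\dg(2-L(r)-L(r'))\bigr).
\end{equation}
Indeed, the difference of the two sides is convex in each variable. At the corners the inequality reads $0.5\le\cos60\dg$, $0.695\le\cos45.9\dg$ and $0.7412\ldots\le\cos31.8\dg$.

\smallskip
{\em Adding two points.}
In the situation of (i), let $t\le1/2$. Let $n$ be the outer unit normal of the wall and $e$ a unit vector parallel to the wall. Put
\[
p_\pm=x+\bigl(\sqrt3+\tfrac98t\bigr)n\pm e.
\]
Let $y\in X\setminus\{x\}$ have height $s$ above the wall and horizontal distance $w$ from $x$. Then $w^2\ge4-s^2-t^2$. Since $(w-1)^2\ge w^2/2-1$, we get
\[
|y-p_\pm|^2\ge(w-1)^2+\bigl(s+\sqrt3+\tfrac t8\bigr)^2\ge1-\tfrac{t^2}2+\bigl(\sqrt3+\tfrac t8\bigr)^2\ge4.
\]
Moreover $2\le|p_\pm-x|\le2+1.04t$. So both points can be added to $X$, and this increases $\ML(x)$ by at least $2-4t$. By \eqref{eq:L12}, statement (i) holds for $t\ge1/8$.

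\smallskip
{\em Low neighbors.}
Now let $t\le1/8$. Call a neighbor \emph{low} if its height is less than $1$, and \emph{high} otherwise. Let $\ML_0$ be the part of $\ML(x)$ coming from the $N$ low neighbors. We claim that $\ML_0\le6$. We may assume $N\ge7$.

Order the low neighbors cyclically around the vertical line through $x$. Let two consecutive ones $y,y'$ have distances $r,r'$ from $x$, heights $z,z'\in[-t,1-t]$ relative to $x$, and horizontal distances $u,u'$ from $x$. Their azimuths differ by at least $\arccos\Phi$, where
\[
\Phi=\frac{\frac12(r^2+r'^2-4)-zz'}{uu'}>0.
\]
For fixed $r,r',z'$, this is a convex function of $z/u$, because $1/u=\sqrt{1+(z/u)^2}/r$. The estimates below give $\Phi<1$ at the extreme heights, hence at all heights. So $\arccos\Phi$ is concave in $z/u$. In bounding the cyclic sum of these angles from below, we may therefore assume that every relative height is $-t$ or $1-t$.

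If $z=z'$, then $\Phi=F_4(u,u')\le F_4(r,r')$, and \eqref{eq:angle} applies. If $z=-t$ and $z'=1-t$, then $\sqrt3\le u'\le\sqrt{r'^2-49/64}\le2.4-0.6L_{y'}$, and
\[
\Phi=F_3(u,u')\le F_3(r,u')\le\cos\bigl(53.9\dg-11\dg(2-L_y-L_{y'})\bigr).
\]
By convexity it suffices to check the last inequality for $r\in\{2,2.52\}$ and
\[
(u',L_{y'})\in\{(\sqrt3,1),\ (1.8,1),\ (\sqrt3,0),\ (2.4,0)\}.
\]
In these cases $F_3$ is at most $0.5889$, $0.728$ or $0.754$ according as $L_y+L_{y'}$ is $2$, $1$ or $0$. The corresponding cosines exceed $0.5891$, $0.732$ and $0.848$.

Summing around the cycle gives $360\ge31.9N+22\ML_0$, which proves the claim for $N\ge8$. For $N=7$ the cycle is odd, so two consecutive heights are equal and we gain $6.1\dg$. Then $360\ge229.4+22\ML_0$, and again $\ML_0\le6$.

\smallskip
{\em High neighbors.}
Take $x$, its neighbors, and the mirror images $\bar y$ in the wall of its $N'$ high neighbors $y$. These points have mutual distances at least $2$. Also $|\bar y-x|\le|y-x|+2t$, so that $L_{\bar y}\ge L_y-t/0.26>-1/2$. Thus \eqref{eq:L12} gives
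\begin{equation}\label{eq:double}
12\ge2\ML(x)-\ML_0-N't/0.26.
\end{equation}
If $N'\le6$, then $\ML(x)\le9+12t$ follows.

Let $N'\ge7$. By \eqref{eq:angle}, the spherical caps of radius $20.6\dg+9.4\dg L_v$ around the directions from $x$ to the other points $v$ of this set do not overlap. The tangent at $L_v=1/2$ shows that $1-\cos(20.6\dg+9.4\dg L_v)\ge0.06+0.07L_v$. For a low neighbor this is at least $0.13L_v$. Comparing areas, we get
\[
2\ge0.14\ML(x)-0.01\ML_0+7(0.12-0.27t).
\]
If $\ML(x)>9+12t$, the right side would exceed $2.04-0.21t>2$. This proves (i).

\smallskip
{\em Wedges.}
If some $t_i\ge1/2$, then (ii) follows from (i). If $1/8\le t_2\le1/2$, add the points $p_\pm$ for the second wall, with $e$ parallel to the edge of the wedge. The outer normals of the walls have inner product $-1/3$, so the new points lie in the first half-space. Now (ii) follows from (i) for the enlarged set. By symmetry it remains to treat $t_1,t_2\le1/8$.

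Let $x'$ be the projection of $x$ to the edge. Then
\[
\eta:=|x-x'|=\sqrt{(9t_1^2+6t_1t_2+9t_2^2)/8}\le\sqrt3/8.
\]
As the wedge is acute, a neighbor $y$ satisfies $\sqrt{4-\eta^2}\le|y-x'|\le|y-x|+\eta$. Hence two neighbors $y,y'$ subtend at $x'$ an angle of at least
\[
\alpha=\arccos F_4(|y-x|+\eta,\,|y'-x|+\eta)\in[42.8\dg,60\dg].
\]
By \eqref{eq:angle},
\begin{equation}\label{eq:delta}
\delta:=60\dg-\alpha\le9.4\dg\,(2-L_y-L_{y'}+\eta/0.26).
\end{equation}
We use spherical coordinates at $x'$ with the edge as axis. Let $\chi\ge\chi'$ be the polar angles of $y$ and $y'$. We need two estimates:
\begin{enumerate}
\item[(a)] $\chi\ge60\dg-1.5\delta$;
\item[(b)] $\chi-\chi'\ge49.3\dg-1.5\delta$, if the azimuths differ by at most $\vartheta/2$.
\end{enumerate}
For (a) we may assume $\chi\le60\dg$. By concavity in $\chi'\in[0,\chi]$,
\[
\cos\alpha\ge\cos\chi\cos\chi'+\tfrac13\sin\chi\sin\chi'\ge\min\{\cos\chi,\,1-\tfrac23\sin^2\chi\}=1-\tfrac23\sin^2\chi.
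\]
So $\chi\ge\arcsin(\sqrt3\sin\frac\alpha2)$. This function equals $60\dg$ at $\alpha=60\dg$, and its derivative is at most $1.5$ for $\alpha\le60\dg$.

For (b) we have $\cos\alpha\ge\cos(\chi-\chi')-(1-H)\sin\chi\sin\chi'$. Since $\sin\chi\sin\chi'\le\cos^2\frac{\chi-\chi'}2$, this gives $\chi-\chi'\ge2\arccos(\cos\frac\alpha2/\cos\frac\vartheta4)$. This function of $\alpha$ is concave. It exceeds $49.3\dg$ at $60\dg$ and $23.5\dg$ at $42.8\dg$, which proves (b).

We may assume that $x$ has at least two neighbors. Let $y^-$ and $y^+$ be those of least and greatest polar angle. The bisecting plane of the wedge splits the others into two classes. For one class, ordered by polar angle, form the chain $y_0=y^-,y_1,\dots,y_m,y_{m+1}=y^+$, and put $\Sigma=\sum_{i=0}^m(L_{y_i}+L_{y_{i+1}})$. The two values of $\Sigma$ add up to $2\ML(x)$. So it suffices to prove $\Sigma\le6+12(t_1+t_2)$.

This is clear for $m\le2$. For $m\ge3$, apply (a) at both poles and (b) to the inner links of the chain. With \eqref{eq:delta} we obtain
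\[
180\ge120+49.3(m-1)-14.1\bigl((m+1)(2+\eta/0.26)-\Sigma\bigr).
\]
The right side increases with $m$, so we may put $m=3$. This gives $\Sigma\le5.27+15.4\eta$. The function $15.4\eta-12(t_1+t_2)$ is convex and less than $0.55$ at the corners of $[0,1/8]^2$. This proves (ii).

\smallskip
{\em Corners.}
In (iii), the directions to the neighbors lie in a spherical triangle with sides $60\dg$. The arcs from its center to the midpoints of its sides cut it into three pieces of diameter less than $36\dg$. By \eqref{eq:angle}, each piece contains at most one of the directions.
\end{proof}

\medskip

{\bf III.}
Let $X$ lie in a half-space, and let $t_x$ be the height of $x$ above the wall. Let $\Pi$ be the open half-space of points at depth greater than $H$ below the wall. For a single ball,
\[
\sigma\area(\Pi\cap\bd B_x)-\vol(\Pi\cap B_x)=A(t_x),
\]
where
\[
A(t)=\pi b\bigl(2\nu-\sqrt2\,b+\tfrac13b^2\bigr),\qquad b=\max\{\sqrt2-H-t,\,0\}.
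\]
In particular $A(0)=\frac49\pi H-2\pi a(1-1/\sqrt3)$. Put
\[
\eps=\kappa+\tfrac13A(0)=0.01299\ldots.
\]
The function $A$ is concave on $[0,0.55]$ and nonnegative for $t\ge0.55$. At $t=0$, $1/8$, $1/2$ and $0.55$, the values of $A+\kappa D$ are $3\eps$, $0.049\ldots$, $0.088\ldots$ and $0.053\ldots$. Hence
\begin{equation}\label{eq:A}
A(t)+\kappa D(t)>3\eps\quad\text{for }0<t\le0.55.
\end{equation}

The \emph{wall graph} has as vertices the points $x\in X$ with $t_x\le0.55$. Two of them are joined if $B_x\cap B_y\cap\Pi\ne\emptyset$. We draw this graph in the wall by orthogonal projection, with straight edges.

\begin{proposition}\label{prop:wall}
The drawing of the wall graph has no crossings, and every edge has distance more than $1.5$ from all vertices other than its ends. If the graph has $n_0$ vertices and $m_0$ edges, then
\begin{equation}\label{eq:wall}
S(\Pi)-\vol(U\cap\Pi)+\kappa\sum_{x\in X}D(t_x)\ \ge\ \eps\,(3n_0-m_0)\ \ge\ 0.
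\end{equation}
Equality in the first inequality requires that all vertices lie on the wall and all edges have length $2$.
\end{proposition}

\begin{proof}
{\em Reduction to pairs.}
Let $|x-y|=2h$ and $\rho=\sqrt{2-h^2}$. The lens $\Lambda=B_x\cap B_y$ lies in the ball of radius $\rho$ around the midpoint of $x,y$. If it meets $\Pi$, then $\rho>H+(t_x+t_y)/2$. So $h<2/\sqrt3$ and $t_x,t_y<0.37$.

Projected vertices have squared distances greater than $3.69$, and edges are shorter than $4/\sqrt3$. So the distance from an edge to another vertex is at least $\sqrt{3.69-4/3}>1.5$. A crossing would be within $2/\sqrt3$ of an end of each of the two edges, which is impossible. Hence $m_0\le3n_0$.

No point of $\Pi$ lies in three of the closed balls. Otherwise its projection to the wall would be at distance less than $2/\sqrt3$ from three points of $X$, and two of these would be at distance less than $2$. By inclusion and exclusion,
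\[
S(\Pi)-\vol(U\cap\Pi)=\sum_xA(t_x)+\sum_{\text{edges }xy}E(x,y),
\]
where
\[
E(x,y)=\vol(\Lambda\cap\Pi)-\sigma\area(\Pi\cap\bd\Lambda)+g(h)\,\theta_{xy}(\Pi).
\]
By \eqref{eq:A} it suffices to prove $E(x,y)\ge-\eps$, with equality only for $h=1$ and $t_x=t_y=0$.

\smallskip
{\em The extremal pair.}
Let $h=1$ and $t_x=t_y=0$. Then $\theta_{xy}(\Pi)=\vartheta$. Each of the two spherical pieces of $\Pi\cap\bd\Lambda$ is a digon with angles $\pi/4$. By the Gauss--Bonnet formula its solid angle is $\omega=\pi/2-\vartheta/\sqrt2-\pi/\sqrt{27}$. The divergence theorem gives
\[
\vol(\Lambda\cap\Pi)=\tfrac23\Bigl(2\sqrt2\,\omega-\bigl(\tfrac\vartheta2-\tfrac{\sqrt2}3\bigr)-H\bigl(\tfrac{2\pi}9-\tfrac1{\sqrt3}\bigr)\Bigr).
\]
Inserting these values, we find
\[
-3E-A(0)=a(6\vartheta-\pi)-\tfrac43\sqrt2-3\kappa\vartheta/\pi.
\]
By \eqref{eq:kappa} this equals $3\kappa$. Hence $E=-\eps$.

\smallskip
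{\em A general pair.}
Let $\tau\ge0$ be the angle between $x-y$ and the wall, and put $2\beta=\theta_{xy}(\Pi)$. Then
\[
\rho\cos\tau\cos\beta=H+\tfrac12(t_x+t_y)\ge H+\sin\tau.
\]
Therefore $\sin\tau<0.184$ and $\beta\le\vartheta/2-\sin\tau$.

We slice $\Lambda$ horizontally through the two rim points at angle $\varphi\in[0,\beta]$ from the lowest one. The slice consists of two circular segments on a common chord of half-length $w=\rho\sin\varphi\le1/\sqrt3$. The centers of the two circles are at distances $q_\pm=h\cos\tau\pm\rho\cos\varphi\sin\tau>0$ from the chord. The element of height is $w\cos\tau\,d\varphi$. By Archimedes' theorem on the area of spherical zones,
\[
-E=\int_0^\beta\Bigl(w\cos\tau\,\bigl(f(w,q_+)+f(w,q_-)\bigr)-2g(h)\Bigr)d\varphi,
\]
where
\[
f(w,q)=(2\nu-q^2-w^2)\arctan\frac wq+qw=\int_0^w(2\nu-w^2+u^2)\,\frac{q\,du}{q^2+u^2}.
\]
The weight $2\nu-w^2+u^2$ is positive. Since $q_+q_-\ge h^2\cos2\tau$, the Cauchy--Schwarz inequality gives, for $u\le1$,
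\[
\cos\tau\sum_\pm\frac{q_\pm}{q_\pm^2+u^2}\le\cos\tau\,\frac{q_++q_-}{q_+q_-+u^2}\le\frac{\cos^2\tau}{\cos2\tau}\cdot\frac{2}{1+u^2}.
\]
Here $\cos^2\tau/\cos2\tau\le1+0.2\sin\tau$. With $\psi(w)=wf(w,1)$, we conclude that
\[
-E\le2\int_0^\beta\bigl((1+0.2\sin\tau)\,\psi(\rho\sin\varphi)-g(h)\bigr)d\varphi.
\]

The derivative $2\nu/(1+w^2)-2w\arctan w$ of $f(w,1)$ is decreasing, and it exceeds $-0.29$ at $w=1/\sqrt3$. So on $(0,1/\sqrt3]$ the function $\psi$ is positive and log-concave, with $\psi'\ge-0.17$. As $1-\rho\le1.19(h-1)$, it follows that $\psi(\rho\sin\varphi)\le\psi(\sin\varphi)+0.12(h-1)$. By \eqref{eq:g}, we may therefore replace $\rho$ and $h$ by $1$ in the last integral.

Put $Q(\beta)=2\int_0^\beta(\psi(\sin\varphi)-g(1))\,d\varphi$. The extremal pair shows that $Q(\vartheta/2)=\eps$. Hence
\[
-E\le Q(\beta)+0.2\sin\tau\,(\eps+\vartheta g(1))\le Q(\beta)+0.008\sin\tau.
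\]
Now $\psi(0.4)$ and $\psi(1/\sqrt3)$ both exceed $0.047$. By log-concavity, $Q$ first decreases and then increases. Moreover $Q'>0.05$ on $[\vartheta/2-0.184,\vartheta/2]$, because $\sin(\vartheta/2-0.184)>0.4$. Thus
\[
Q(\beta)\le\max\{0,\,Q(\vartheta/2-\sin\tau)\}\le\eps-0.05\sin\tau,
\]
and $E\ge-\eps$ follows. Equality requires $\beta=\vartheta/2$, which forces $h=1$ and $t_x=t_y=0$.
\end{proof}

\medskip

{\bf IV.}
Now let $X$ lie in a regular tetrahedron $T$ of edge length $\ell\ge2$, and assume that $X$ contains the four vertices of $T$. Moving all faces outward by $H$ gives a tetrahedron $T^+$ of edge length $\ell+4$. Define a measure $G$ by
\[
G(W)=\vol(W\setminus U)+S(W).
\]
For a vertex $o$ of $T$, let $W_o$ be the set of interior points of $T^+$ whose nearest point in $T$ is $o$. For an edge $e$, let $W_e$ be the set of interior points of $T^+\setminus T$ whose nearest point in $T$ is in the relative interior of $e$. These ten sets are disjoint. Let $b_e$ be the number of points of $X$ at distance less than $1/\sqrt3$ from $e$.

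\begin{proposition}\label{prop:edge}
For every vertex $o$ and every edge $e$ of $T$,
\[
G(W_o)\ge\frac{\sqrt2}3-3\eps,\qquad G(W_e)+2\eps\,(b_e-1)\ge\frac{\sqrt2}{18}\,\ell.
\]
\end{proposition}

\begin{proof}
{\em Vertices.}
Inside $W_o$ the set $U$ agrees with $B_o$. Translates of the four congruent sets $W_o$ fit together to form a tetrahedron of edge length $4$. The concentric ball of radius $\sqrt2$ sticks out of it in four disjoint caps. Therefore
\[
4G(W_o)\ge\tfrac{16}3\sqrt2-4\pi a-4A(0)=\tfrac43\sqrt2-12\eps.
\]

\smallskip
{\em Sections through an edge.}
We use cylindrical coordinates $(\xi,r,\varphi)$ around $e$, with $\varphi$ measured from the outer bisector of the dihedral angle. Then $W_e$ is given by $0<\xi<\ell$, $|\varphi|\le(\pi-\vartheta)/2$ and
\[
0<r<K(\varphi)=H/\sin(\vartheta/2+|\varphi|).
\]
Fix $\varphi$ with $|\varphi|<\varphi_1:=\pi/2-\vartheta$. Then $K=K(\varphi)\in(1,\sqrt2]$.

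Let $x\in X$ have coordinate $\xi_x\in[0,\ell]$ and distance $\eta_x$ from $e$. Let $-p_x$ be its component in the direction $\varphi$. Then $p_x\ge\eta_x\cos(\vartheta/2+\varphi_1)=\eta_x/\sqrt3$. The ball $B_x$ meets the half-plane $\varphi$ in the set $r<R_x(\xi)$, where
\begin{equation}\label{eq:R}
R_x^2+2p_xR_x=2-\eta_x^2-(\xi-\xi_x)^2.
\end{equation}
We put $R_x=0$ where the right side is negative, and $R=\max_xR_x$.

Where $R=R_x>0$, the area element of $\bd U$ is $\sqrt2R\,d\xi\,d\varphi/(R+p_x)$, and $R+p_x\le\sqrt2$. So the volume and area terms of $G$ have, with respect to $d\xi\,d\varphi$, the density
\[
\Gamma(\xi)=\tfrac12(K^2-R^2)+\nu\,\frac R{R+p_x}\quad\text{if }R<K,
\]
and $\Gamma(\xi)=0$ otherwise. The second term is omitted if $R=0$.

A \emph{crease} is a point of the half-plane that lies in $W_e\cap\bd U$ and on the rim of a pair with $h\le1.22$. Give it the weight $g(1)r$. Rims have radius at most $1$, so the angular measure of a rim arc is at least $\int r\,|d\varphi|$. By \eqref{eq:g}, the rim terms of $G(W_e)$ are at least the integral over $\varphi$ of the total weight of the creases.

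We compare with a row of points on $e$ at spacing $2$. At distance $v\in[0,1]$ from the nearest point of the row, its density is
\[
\Gamma_0(v)=\tfrac12(K^2-2+v^2)+\nu\quad\text{if }v>v_0:=\sqrt{2-K^2},
\]
and $\Gamma_0(v)=0$ otherwise. Since $\nu<1/3$, the mean density satisfies
\begin{equation}\label{eq:M}
M=\int_0^1\Gamma_0(v)\,dv=\tfrac12(K^2-1)+\nu(1-v_0)-\tfrac13(1-v_0^3)\le\tfrac12(K^2-1).
\end{equation}
Put $\eps'=\eps/\varphi_1=0.0382\ldots$. We claim that
\begin{equation}\label{eq:section}
\int_0^\ell\Gamma\,d\xi+(\text{weight of all creases})+\eps'(b_e-1)\ge\ell\Bigl(M+\frac{g(1)+\eps'}2\Bigr).
\end{equation}

\smallskip
{\em Proof of the claim.}
Call $x$ \emph{prominent} if $R_x>1$ somewhere. Then $R_x>1$ exactly on an interval $I_x$ with center $\xi_x$ and half-length $w_x=\sqrt{1-\eta_x^2-2p_x}>0$. This forces $\eta_x<1/\sqrt3$, so there are at most $b_e$ prominent points. The two ends of $e$ are among them.

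The open unit balls around the points of $X$ are disjoint. For prominent $x$, the unit ball cuts from the line of $e$ a chord with center $\xi_x$ and half-length $\sqrt{1-\eta_x^2}\ge w_x+p_x$. Hence the intervals $I_x$ are disjoint. If $x,y$ are consecutive prominent points, the gap between $I_x$ and $I_y$ has length $d\ge p_x+p_y$.

On $I_x$ put $v=|\xi-\xi_x|/w_x$. By \eqref{eq:R},
\[
2-R^2\ge v^2w_x^2+1-w_x^2\ge v^2+2p_x(1-v^2).
\]
Also $R/(R+p_x)\ge1-p_x$. Thus $\Gamma\ge\Gamma_0(v)-p_x\max\{\nu-1+v,0\}$. So the integral of $\Gamma$ over either half of $I_x$ is at least $w_xM-p_x\nu^2/2$. In the gap we have $R\le1$, and by \eqref{eq:M},
\[
\Gamma\ge\tfrac12(K^2-R^2)+\sigma R\ge\tfrac12(K^2-1)+\sigma\ge M+\sigma.
\]
Together these give
\[
\int_{\xi_x}^{\xi_y}\Gamma\,d\xi\ge(\xi_y-\xi_x)M+(\sigma-\nu^2/2)\,d\ge(\xi_y-\xi_x)M+0.126\,d.
\]
We have $\xi_y-\xi_x\le2+d$ and $(g(1)+\eps')/2<0.03$. Therefore \eqref{eq:section} follows by summing over consecutive pairs, once we show that
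\[
0.096\,d+(\text{weight of the creases over the closed gap})\ge g(1).
\]

This is clear if $d\ge0.22$. Let $d<0.22$. Consider the first point of the closed gap at which $R_z\ge R_x$ for some $z\ne x$. It exists, since $R_y=1\ge R_x$ at the end of the gap. There $R=R_x=R_z\le1$, and \eqref{eq:R} gives
\[
R^2\ge1+w_x^2-(w_x+d)^2\ge1-2d-d^2.
\]
We have found a point of $\bd U$ on the rim of $x,z$. Its distance from $T$ is $R$, so this rim has radius at least $R$. Hence its parameter $h$ satisfies $h^2\le2-R^2\le(1+d)^2$, and the point is a crease. Its weight is at least $g(1)R^2\ge g(1)-0.046\,d$. This proves \eqref{eq:section}.

\smallskip
{\em The constant.}
Integrating \eqref{eq:section} over $|\varphi|<\varphi_1$ gives
\[
G(W_e)+2\eps(b_e-1)\ge\tfrac\ell2\,(G_0+2\eps),
\]
where $G_0$ is the value of $G$ on one period of $W_e$ for the comparison row. (For $|\varphi|>\varphi_1$ we have $K<1$, and the row covers $W_e$.)

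One period of $W_e$ has volume $\frac43\sqrt2$. On one period of the whole sector $|\varphi|\le(\pi-\vartheta)/2$, the value of $S$ minus the volume covered by the row is
\[
(\pi-\vartheta)\bigl(2\nu+g(1)-\tfrac53\bigr)=(\pi-\vartheta)\bigl(\tfrac\kappa\pi-2a\bigr).
\]
The part outside $T^+$ accounts for two half caps and two halves of an extremal lens, that is, for $A(0)-\eps$. So by \eqref{eq:kappa},
\[
G_0+2\eps=\tfrac43\sqrt2+(\pi-\vartheta)\bigl(\tfrac\kappa\pi-2a\bigr)-A(0)+3\eps=\tfrac19\sqrt2.\qedhere
\]
\end{proof}

\medskip

{\bf Finish.}
We prove Theorem \ref{thm:main}. Let $X$ lie in a regular tetrahedron $T$ of edge length $\ell=2s$. If $\ell<2$, then $|X|\le1$ and the theorem is clear. So let $\ell\ge2$.

Any two points of $T$ subtend an angle of at most $60\dg$ at a vertex. Hence at most one point of $X$ is at distance less than $2$ from that vertex. We move this point to the vertex, or we add the vertex to $X$ if there is no such point. (For the planar version of this step see \cite[Theorem 2.3]{WYZ26}, where it is credited to Davis.) Thus we may assume that $X$ contains all four vertices.

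For a face $F$, let $t_F(x)$ be the distance of $x$ from the plane of $F$, and let $\Pi_F$ be the half-space of step III. If three of the numbers $t_F(x)$ are less than $1/2$, then $x$ is within $1.5/H<2$ of a vertex, so it is that vertex. Proposition \ref{prop:nb} therefore gives
\begin{equation}\label{eq:sumD}
12-\ML(x)\ge\sum_FD(t_F(x))\quad\text{for all }x\in X.
\end{equation}
The sum of two outer unit normals of $T$ has length $2/\sqrt3$. So a point in two of the half-spaces $\Pi_F$ is at distance more than $\sqrt3H=\sqrt2$ from $T$. Thus the sets $\overline U\cap\Pi_F$ are disjoint. Proposition \ref{prop:hales} and \eqref{eq:sumD} now yield
\begin{multline}\label{eq:master}
\vol T^+\ge4\sqrt2\,|X|+G(T^+)\\
+\sum_F\Bigl(S(\Pi_F)-\vol(U\cap\Pi_F)+\kappa\sum_xD(t_F(x))\Bigr).
\end{multline}

Let the wall graph of $F$ have $n_F$ vertices and $m_F$ edges. It is drawn inside $F$. A point counted by $b_e$, for a side $e$ of $F$, is one of its vertices, because $\sin\vartheta/\sqrt3<0.55$. Join each such vertex perpendicularly to $e$, and from there to a new vertex $v_e$ outside $F$. Also join the three new vertices to each other. The perpendiculars are shorter than $0.58$, so by Proposition \ref{prop:wall} no crossings arise. Euler's formula gives $m_F+\sum_{e\subset F}b_e+3\le3(n_F+3)-6$, that is,
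\begin{equation}\label{eq:euler}
3n_F-m_F\ge\sum_{e\subset F}b_e.
\end{equation}

We insert \eqref{eq:wall}, \eqref{eq:euler} and Proposition \ref{prop:edge} into \eqref{eq:master}:
\begin{align*}
\vol T^+-4\sqrt2\,|X|&\ge\sum_oG(W_o)+\sum_e\bigl(G(W_e)+2\eps b_e\bigr)\\
&\ge4\Bigl(\frac{\sqrt2}3-3\eps\Bigr)+6\Bigl(\frac{\sqrt2}{18}\ell+2\eps\Bigr)=\frac{\sqrt2}3(\ell+4).
\end{align*}
Since $\vol T^+=\frac{\sqrt2}{12}(\ell+4)^3$ and $\ell=2s$, this is the required inequality
\[
|X|\le\frac{(s+2)^3-(s+2)}6.
\]

Suppose that equality holds. Then no vertex was added to $X$. Fix a face $F$. Equality holds in \eqref{eq:euler}, all vertices of the wall graph lie in $F$, and all its edges have length $2$. Let $j(x)$ be the number of sides of $F$ at distance less than $1/\sqrt3$ from the vertex $x$. We claim that $x$ has degree at most $6-2j(x)$. The edges at $x$ make angles of at least $60\dg$, which settles the case $j(x)=0$. If $j(x)=1$, five edges would include one that advances by at least $1$ toward the nearby side, and it would leave $F$. If $j(x)\ge2$, then $x$ is a corner of $F$, so $j(x)=2$ and the degree is at most $2$.

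By equality in \eqref{eq:euler}, every degree equals $6-2j(x)$. Starting at a corner and following the sides, we see that $s$ is an integer and that $X$ contains all points of the hexagonal lattice on the boundary of $F$. An interior lattice point in $X$ has $j=0$, so its six neighbors form a regular hexagon. By connectivity, $X$ contains the full hexagonal layer in $F$.

Every point of $F$ is within $2/\sqrt3$ of this layer. So the remaining points of $X$ have height at least $2H$. They lie in a tetrahedron of edge length $\ell-2$, where they attain the bound again. By induction, $X$ is the pile.

Finally, no point was moved at the outset. A point of $T$ at distance strictly between $0$ and $2$ from a vertex is at distance less than $2$ from the neighbors of that vertex in the pile, so the last move cannot have occurred. This proves Theorem \ref{thm:main}.\qed

\medskip

{\bf Slabs and polytopes.}
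For Theorem \ref{thm:poly}, let $X\subset2\lambda P$. Delete the $O(\lambda)$ points that are within $0.6$ of two facet planes. For the remaining set, \eqref{eq:sumD} follows from Proposition \ref{prop:nb}(i). The sets $\overline U\cap\Pi_F$ are disjoint because $\sqrt2-H<0.6$. Propositions \ref{prop:hales} and \ref{prop:wall} then give
\begin{align*}
4\sqrt2\,|X|&\le\vol\Bigl(U\setminus\bigcup_F\Pi_F\Bigr)\\
&\le\vol(2\lambda P)+H\area(\bd2\lambda P)+O(\lambda),
\end{align*}
which is the assertion.

For Theorem \ref{thm:slab} with $w\ge1/2$, let $X\subset[0,2R]^2\times[0,2w]$. We use only the two horizontal walls. No point is at distance less than $1/2$ from both, so the same argument gives
\[
4\sqrt2\,|X|\le(2R+2\sqrt2)^2(2w+2H).
\]
For $w<1/2$ we return to the original scale and project to a wall. The projected points have distances at least $\sqrt{1-w^2}$. By Thue's theorem on circle packings there are at most $2R^2/(\sqrt3(1-w^2))+O(R)$ of them. This suffices, since $1/(1-w^2)\le1+\frac23w$.\qed

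\section{Extensions}\label{sec:ext}

We mention three questions that our proofs leave open.

\medskip

{\em Other polytopes.}
For the other containers in Sch\"urmann's conjecture, Theorem \ref{thm:poly} leaves an error of the order of the edge length. The regular octahedron is the natural next case. Its dihedral angles are obtuse, so the caps beyond adjacent walls overlap. Both Proposition \ref{prop:nb}(ii) and Proposition \ref{prop:edge} would have to be replaced.

\medskip

{\em One sphere less.}
Do $\binom{k+3}3-1$ spheres need as large a tetrahedron as $\binom{k+3}3$ spheres? This is the spatial form of the Erd\H os--Oler problem solved in \cite{WYZ26}. For $k\ge1$, Theorem \ref{thm:main} shows that the edge length can decrease by at most $O(k^{-2})$.

\medskip

{\em Other widths.}
The bound in Theorem \ref{thm:slab} is attained at the multiples of $\sqrt{2/3}$. We do not determine the densest packings at the widths in between.

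\section{Kepler's assertion}\label{sec:kepler}

Spheres of diameter $1$ lie in a regular tetrahedron of edge length $\lambda$ exactly if their centers lie in the concentric tetrahedron of edge length $\lambda-\sqrt6$. So Theorem \ref{thm:main} gives the following solution of the container problem.

\begin{corollary}
Let $C$ be a regular tetrahedron of edge length $1$. For every integer $k\ge0$,
\[
\lambda\Bigl(C,\binom{k+3}3\Bigr)=k+\sqrt6,
\]
and the cannonball pile is the only packing that attains this value.
\end{corollary}

We can also fix the container and shrink the spheres. For a smooth convex body, \cite{Sch06} provides arbitrarily small radii at which no close packing has the maximum number of spheres. For the tetrahedron there are arbitrarily small radii at which the opposite is true.

\begin{corollary}
Let $k\ge0$ be an integer and $r=1/(2k+2\sqrt6)$. A regular tetrahedron of edge length $1$ holds at most $\binom{k+3}3$ spheres of radius $r$. Every arrangement other than the cannonball pile has fewer spheres.
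\end{corollary}

\end{document}
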